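\documentclass[a4paper,11pt,reqno]{article}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{maintheorem}{Main Theorem}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\cd}{cd}
\DeclareMathOperator{\gd}{gd}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\frakF}{\mathfrak{F}}
\newcommand{\ncl}[1]{\langle\!\langle #1\rangle\!\rangle}

\begin{document}

\title{An Eilenberg--Ganea Phenomenon for\\ Subgroups of Finite Index}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
By a theorem of Serre, a torsion-free group has the same cohomological
dimension as its subgroups of finite index. We show that the corresponding
statement for the geometric dimension is false: there is a finitely generated
torsion-free group of geometric dimension~$3$ with a subgroup of index~$2$
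whose geometric dimension is~$2$.
\end{abstract}

\section{Introduction and Preliminaries}

The \emph{geometric dimension} $\gd G$ of a discrete group $G$ is the least
dimension of an aspherical CW-complex with fundamental group $G$, with no
restriction on the number of cells. The \emph{cohomological dimension} $\cd G$
is the projective dimension of $\Z$ over $\Z G$. Neither number increases on
passing to a subgroup. By theorems of Eilenberg--Ganea~\cite{EG},
Stallings~\cite{St} and Swan~\cite{Sw}, the two are equal unless $\cd G=2$ and
$\gd G=3$. The Eilenberg--Ganea Conjecture asserted that this exception never
occurs.

The exception was first observed for classifying spaces for families of
subgroups. Brady, Leary and Nucinkis~\cite{BLN} found it for proper actions of
certain Coxeter groups, and Fluch and Leary~\cite{FL} for actions with
virtually cyclic stabilisers. For free actions, Bestvina and Brady~\cite{BB}
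constructed groups which contradict either the Eilenberg--Ganea Conjecture or
Whitehead's asphericity conjecture. A recent preprint of OpenAI~\cite{OAI}
shows that a Bestvina--Brady group does have $\cd G=2$ and $\gd G=3$. The
failure of the conjecture also follows from the proof of Whitehead's conjecture
announced in~\cite{Wh}.

Thus the geometric dimension is an invariant in its own right, and one can ask
which theorems about the cohomological dimension hold for it. Serre's
theorem~\cite[VIII.3.1]{Br} says that $\cd G=\cd H$ whenever $G$ is
torsion-free and $H$ has finite index in $G$. For proper actions of groups with
torsion, the dimension can drop on passing to a subgroup of finite
index~\cite{LP}, because of the fixed sets of finite subgroups. We show that it
can drop for torsion-free groups too, and in every pattern allowed by
monotonicity. Recall that a \emph{family} of subgroups contains the trivial
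subgroup, and contains all conjugates and all subgroups of each of its members.

\begin{maintheorem}
Let $Q$ be a finite group and let $\frakF$ be a family of subgroups of $Q$.
There are a finitely generated torsion-free group $G$ with $\cd G=2$ and an
epimorphism $\sigma\colon G\to Q$ such that the following holds for every
$J\leq Q$.
\begin{itemize}
\item If $J\in\frakF$, then $\gd\sigma^{-1}(J)=2$.
\item If $J\notin\frakF$, then $\gd\sigma^{-1}(J)=3$.
\end{itemize}
\end{maintheorem}

Taking $Q=\Z/2$ and $\frakF=\{1\}$ gives a finitely generated torsion-free
group $G$ and a subgroup $H$ with
\[
 [G:H]=2,\qquad \gd H=2\qquad\text{and}\qquad \gd G=3.
\]
So among finitely generated torsion-free groups the geometric dimension is not
a commensurability invariant, and hence not a quasi-isometry invariant. The
proof uses neither Bestvina--Brady groups nor the results of~\cite{OAI,Wh}, and
it is therefore also an independent disproof of the Eilenberg--Ganea
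Conjecture.

Our obstruction to having dimension $2$ is a tower argument in the manner of
Adams~\cite{Ad} and Howie~\cite{Ho}, with coefficients twisted by a character.
Obstructions of this kind, applied to elements of finite order, underlie the
recent counterexamples to Wall's D(2) problem due to OpenAI, to Bartholdi,
Bridson, Mikhailov and Nicholson, and to Ivanov; see the introduction
of~\cite{Iv}. The closest earlier result is Ivanov's~\cite[Theorem~A]{Iv}: a
D(2)-complex which is not homotopy equivalent to a $2$-complex, although one of
its $48$-fold covers is. That complex is not aspherical, and its fundamental
group has torsion. Our work consists in reproducing this behaviour with
aspherical complexes. As in the Kan--Thurston construction~\cite{KT} we attach
aspherical pieces to control homology; here the pieces are hyperbolic
$3$-manifolds.

The $3$-manifolds are described in Section~\ref{sec:blocks}. In
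Section~\ref{sec:construction} we use them to build a countable group $G_J$
mapping onto a given non-trivial finite group $J$. Theorem~\ref{thm:lower}
shows that $\gd G_J\geq3$, and Theorem~\ref{thm:upper} that the preimage of
every proper subgroup of $J$ has geometric dimension at most $2$. The Main
Theorem is deduced from these two statements in Section~\ref{sec:fg}.

\medskip

The construction uses infinitely many relators. We do not know whether the
group in the Main Theorem can be chosen to be finitely presented.

Throughout, $[g,h]=ghg^{-1}h^{-1}$, and $\C_\rho$ is the local coefficient
system defined by a homomorphism $\rho$ from a fundamental group to
$\C^\times$. We use the same symbol for its pullbacks.

\section{Marked $3$-Manifolds and Dehn Filling}
\label{sec:blocks}

Until Section~\ref{sec:fg} we fix a finite group $J$ of order $m\geq2$,
generated by $r$ elements. Let $E$ be the free product of $r$ cyclic groups of
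order $m$, and fix an epimorphism $E\to J$. Let $R$ be a wedge of $3r$ circles
and let $z_1,\dots,z_{3r}$ be the standard basis of $\pi_1R$. Define
$\varepsilon\colon\pi_1R\to E$ by sending $z_1,\dots,z_r$ to generators of the
$r$ factors and the remaining $z_j$ to $1$.

Let $k\geq1$ and let $\Sigma$ be a closed orientable surface of genus $2k+3r$.
A \emph{marking} of $\Sigma$ consists of a decomposition $\Sigma=F\cup F'$
along a circle through the base point, where $F'$ has genus $k$, and a basis
$a_i,b_i,p_j,q_j$ of the free group $\pi_1F$ in which $\partial F$ reads
\[
 \prod_{i=1}^{k}[a_i,b_i]\prod_{j=1}^{3r}[p_j,q_j].
\]
A marking determines an epimorphism $\psi\colon\pi_1\Sigma\to\pi_1R$, which
sends $p_j$ to $z_j$ and kills $\pi_1F'$ and all $a_i$, $b_i$ and $q_j$.

The first lemma is a version of Baumslag's proof that orientable surface groups
are residually free~\cite{Ba}, with some control over the automorphisms used.

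\begin{lemma}
\label{lem:twist}
Let $\psi\colon\pi_1\Sigma\to\pi_1R$ be an epimorphism, let
$K=\ker(\varepsilon\psi)$, and let $\Phi\subset\pi_1\Sigma\setminus\{1\}$ be
finite. There is an automorphism $\tau$ of $\pi_1\Sigma$ such that
$\psi\tau(g)\neq1$ for all $g\in\Phi$, and $\tau(g)\equiv g$ modulo $[K,K]$ for
all $g\in\pi_1\Sigma$.
\end{lemma}

\begin{proof}
Any two epimorphisms from a closed orientable surface group onto the same free
group differ by an automorphism of the surface group~\cite{GKZ}. So it suffices
to prove the lemma for one $\psi$ and every $\Phi$.

For $1\leq j\leq r$ put $\alpha_j=z_{r+j}$ and $\beta_j=z_{2r+j}$. The identity
\[
 \prod_{j=1}^r\bigl[z_j,[\alpha_j,\beta_j]\bigr]
 =\prod_{j=1}^r[z_j\alpha_jz_j^{-1},z_j\beta_jz_j^{-1}]\,[\beta_j,\alpha_j]
\]
defines a $\pi_1$-surjective map to $R$ from a closed surface
$\Sigma'\cup\Sigma''$, where $\Sigma'$ and $\Sigma''$ have genus $r$ and $2r$
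and meet in a circle. The $2r$ entries of the outer commutators on the left
freely generate a subgroup of $\pi_1R$, and so do the $4r$ entries on the
right. Hence the map is $\pi_1$-injective on both $\Sigma'$ and $\Sigma''$. It
sends $\pi_1\Sigma''$ into $\ker\varepsilon$.

Cut $\Sigma''$ into a twice-holed torus adjacent to $\Sigma'$ and a one-holed
surface of genus $2r-1$. Replace the twice-holed torus by a chain of $2k+1$
copies of it, each glued to the next as its mirror image. The result is a
surface $\Sigma$ of genus $2k+3r$. Folding the chain up gives a map
$\Sigma\to\Sigma'\cup\Sigma''$ of degree one, and so an epimorphism
$\psi\colon\pi_1\Sigma\to\pi_1R$. The surface $\Sigma$ is cut by $2k+2$ circles
into pieces on each of which $\psi$ is injective. Each circle bounds a
subsurface which is folded into $\Sigma''$, and therefore represents an element
of $[K,K]$.

Let $\theta$ be the product of the Dehn twists in these circles, with the base
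point off the circles. Let $g\in\pi_1\Sigma$. In the universal cover, list in
order the lifts $\ell_1,\dots,\ell_s$ of the circles which separate the base
point from its translate by $g$. Then
\[
 \theta^n(g)=g_1^n\cdots g_s^n\,g,
\]
where $g_i$ is a generator of the stabiliser of $\ell_i$. In particular
$\theta^n(g)\equiv g$ modulo $[K,K]$.

Suppose that $g\neq1$. If $s=0$, then $g$ lies in the fundamental group of one
piece, so $\psi\theta^n(g)=\psi(g)\neq1$. If $s>0$, then all $\psi(g_i)$ are
non-trivial. Moreover $g_i$ and $g_{i+1}$ stabilise different boundary lines of
one lifted piece, so $\psi(g_i)$ and $\psi(g_{i+1})$ do not commute. The
cancellation between their $n$th powers in the free group $\pi_1R$ is then
bounded independently of $n$, and the length of $\psi\theta^n(g)$ tends to
infinity. Thus $\tau=\theta^n$ works for large $n$.
\end{proof}

We need group theoretic Dehn filling in the following form. The first assertion
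is due to Osin~\cite{Os} and Groves--Manning~\cite{GM}, and the second is the
Cohen--Lyndon theorem of Sun~\cite{Su}. Their results apply because $\Pi$ is
hyperbolic relative to $\Lambda$, see~\cite{Bo}.

\begin{theorem}
\label{thm:filling}
Let $\Lambda$ be a malnormal quasiconvex subgroup of a torsion-free word
hyperbolic group $\Pi$. There is a finite set
$\Phi\subset\Lambda\setminus\{1\}$ with the following property. If $N$ is a
normal subgroup of $\Lambda$ disjoint from $\Phi$, and $\ncl N$ is its normal
closure in $\Pi$, then
\begin{enumerate}
\item $\Lambda\cap\ncl N=N$, and
\item $\ncl N$ is the free product of the subgroups $gNg^{-1}$, where $g$ runs
through a suitable left transversal of $\Lambda\ncl N$ in $\Pi$.
\end{enumerate}
\end{theorem}

The hypotheses hold for $\Pi=\pi_1M$ and $\Lambda=\pi_1\partial M$ when $M$ is
a compact hyperbolic $3$-manifold with connected totally geodesic boundary. In
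this case we write $\Phi_M$ for the finite set.

\begin{lemma}
\label{lem:glue}
Let $M$ be such a manifold, let $X$ be an aspherical CW-complex, and let
$f\colon\partial M\to X$ be a map with $\ker f_*\cap\Phi_M=\emptyset$. Then
$X\cup_fM$ is aspherical, and $\pi_1X$ embeds in its fundamental group.
\end{lemma}

\begin{proof}
Put $N=\ker f_*$. By Theorem~\ref{thm:filling}(1), the fundamental group is the
amalgam of $\pi_1X$ and $\Pi/\ncl N$ over their common subgroup $\Lambda/N$.
So the universal cover is obtained from disjoint copies of the contractible
space $\widetilde X$ by attaching copies of the cover $M'$ of $M$ with group
$\ncl N$ along their boundaries. The manifold $M'$ and its boundary components
are aspherical, and the fundamental groups of the latter are the free factors
in Theorem~\ref{thm:filling}(2). Hence $H_i(\partial M')\to H_i(M')$ is an
isomorphism for $i\geq1$, and $H_i(M',\partial M')=0$ for $i\geq2$. By
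excision the universal cover has no homology in degrees $i\geq2$, so it is
contractible.
\end{proof}

\begin{lemma}
\label{lem:block}
For every $k\geq1$ there are a compact orientable hyperbolic $3$-manifold $M$
with connected totally geodesic boundary of genus $2k+3r$, a marking of
$\partial M$, and an epimorphism $\eta\colon\pi_1M\to E$, such that
\begin{enumerate}
\item the restriction of $\eta$ to $\pi_1\partial M$ is $\varepsilon\psi$;
\item $\ker\eta$ is generated by its commutator subgroup and the
$\pi_1M$-conjugates of the $a_i$, $b_i$ and $q_j$;
\item $\ker\psi\cap\Phi_M=\emptyset$;
\item $H_2(M;\C)=0$, and the $a_i$, $b_i$ and $q_j$ form a basis of
$H_1(M;\C)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\Sigma_k$ be the closed orientable surface of genus $k$. Form the
orientable manifold $M_0$ by attaching $3r$ one-handles to
$\Sigma_k\times[0,1]$ along $\Sigma_k\times\{0\}$. Then
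\[
 \pi_1M_0=\pi_1\Sigma_k*\langle\lambda_1\rangle*\dots*
 \langle\lambda_{3r}\rangle.
\]
By Myers' theorem~\cite{My}, every proper arc in a compact orientable
$3$-manifold without spherical boundary components is homotopic, relative to
its ends, to an arc whose exterior is Haken, $\partial$-irreducible, atoroidal
and anannular. Let $M$ be the exterior of such an arc joining the two
components of $\partial M_0$. Its boundary is connected of genus $2k+3r$, and
by Thurston's hyperbolisation theorem~\cite{Th} it has a hyperbolic metric with
totally geodesic boundary.

A meridian of the arc cuts $\partial M$ into $F$ and $F'$, where $F'$ comes
from $\Sigma_k\times\{1\}$. Choose the marking so that, in $\pi_1M_0$, the
$a_i$ and $b_i$ generate $\pi_1\Sigma_k$ and
\[
 (p_j,q_j)=(\lambda_j,\lambda_j^m)\quad\text{for }j\leq r,\qquad
 (p_j,q_j)=(1,\lambda_j)\quad\text{for }j>r.
\]
This is a choice of two slopes on the boundary of each one-handle. The kernel
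of $\pi_1M\to\pi_1M_0$ is normally generated by $\partial F$, which lies in the
normal closure of the $a_i$, $b_i$ and $q_j$. Hence the quotient of $\pi_1M$ by
this normal closure is $E$. Let $\eta$ be the quotient map. It kills $\pi_1F'$,
whose image in $\pi_1M_0$ is conjugate to $\pi_1\Sigma_k$. So (1) and (2) hold.

Now take $\tau$ from Lemma~\ref{lem:twist} with $\Phi=\Phi_M$, and move the
marking by a homeomorphism of $\partial M$ inducing $\tau^{-1}$. This replaces
$\psi$ by $\psi\tau$, so (3) holds. Since $K\leq\ker\eta$, each element of
$\pi_1\partial M$ is moved only by an element of $[\ker\eta,\ker\eta]$. Thus
(1) and (2) remain true.

The group $E$ has finite abelianisation, so (2) implies that the $2k+3r$
classes $a_i,b_i,q_j$ span $H_1(M;\C)$. On the other hand
$\chi(M)=\frac12\chi(\partial M)$ gives
$\dim H_1(M;\C)=2k+3r+\dim H_2(M;\C)$. This proves (4).
\end{proof}

\section{The Construction}
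\label{sec:construction}

Let $(X,B)$ be a pair of finite connected CW-complexes, equipped with a perfect
normal subgroup $P$ of $\pi_1B$, a homomorphism
$\rho\colon\pi_1B\to\C^\times$ and an epimorphism $\sigma\colon\pi_1B\to J$,
both trivial on $P$. We call the pair \emph{admissible} if
\begin{enumerate}
\item[(A1)] $X$ is aspherical;
\item[(A2)] $X$ is obtained from $B$ by attaching $2$-cells along loops
representing elements of $P$;
\item[(A3)] $H_2(B;\C_\rho)=0$.
\end{enumerate}
By (A2), both $\rho$ and $\sigma$ factor through $\pi_1X$.

In the next lemma a stable letter is used to make a normal closure perfect.
This follows the pattern of Ivanov's examples~\cite{Iv}.

\begin{lemma}
\label{lem:seed}
There is an admissible pair $(X_0,B_0)$ of $2$-complexes such that $\rho$ is
non-trivial on a finitely generated subgroup $S\leq\pi_1X_0$ with finite
abelianisation.
\end{lemma}

\begin{proof}
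Let $B_0$ be the wedge of $r$ circles and the complexes of the presentations
\[
 \Delta=\langle x,y,t\mid x^3=y^{27},\ t(x^2y^{-18})t^{-1}=y^2\rangle
\]
and
\[
 \langle h_i\ (i\in\Z/4)\mid h_{i+1}^{-1}h_ih_{i+1}=h_i^2\rangle.
\]
The second is Higman's group. It is perfect, its generators have infinite
order, and its presentation complex is aspherical~\cite{DV}. Form $X_0$ by
attaching a $2$-cell along $y^6h_1^{-1}$. Let $\rho$ send $x$ and $y$ to
$\zeta=e^{\pi i/3}$ and all other generators to $1$. Let $\sigma$ send the $r$
circles to generators of $J$ and all other generators to $1$. Let $P$ be the
normal closure of $y^6$ and the $h_i$.

The amalgam $\langle x,y\mid x^3=y^{27}\rangle$ is torsion-free. Its elements
$g=x^2y^{-18}$ and $y^2$ are non-trivial, since $\rho$ sends them to $\zeta^2$.
So $\Delta$ is an HNN extension over an infinite cyclic group. Up to homotopy,
$X_0$ is therefore built from aspherical complexes by taking wedges and
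attaching cylinders along loops of infinite order. This gives (A1).

For (A3), consider the twisted boundary map of $B_0$. The relators of Higman's
group map, up to sign, to the four edges $h_i$. The second relator of $\Delta$
is the only one involving $t$, and its coefficient on that edge is
$1-\zeta^2\neq0$. The first has coefficient $1+\zeta+\zeta^2\neq0$ on the edge
$x$. So the boundary map is injective.

To see that $P$ is perfect, it suffices to show that the normal closure $D$ of
$y^6$ in $\Delta$ is perfect. The $\Delta/D$-module $D/[D,D]$ is generated by
the class $v$ of $y^6$. The element $x^6=y^{54}$ lies in $D$ and has class
$9v$. Put $\nu=1+x^2+x^4\in\Z[\Delta/D]$, so that $\nu^2=3\nu$. Expanding
$g^3=(x^2y^{-18})^3$ shows that its class is
\[
 w=9v-3\nu v=(3-\nu)\,3v.
\]
Thus $\nu w=0$. But $g$ acts as $x^2$ and fixes $w$, so $\nu w=3w$. Hence
$3w=0$. The second relation gives $v=tw$, so $3v=0$. The displayed formula now
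gives $w=0$, and therefore $v=0$.

Finally, let $S$ be generated by $y$ and the $h_i$. Its abelianisation is
generated by $y$ and has order dividing $6$, and $\rho(y)\neq1$.
\end{proof}

From an admissible pair $(X,B)$ we now construct a new pair $(X',B')$. Let
$\delta$ be a $2$-cell of $X\setminus B$. As $P$ is perfect, the attaching loop
of $\delta$ represents a product $\prod_{i=1}^k[u_i,v_i]$ with $k\geq1$ and
$u_i,v_i\in P$. Let $M_\delta$ be a manifold as in Lemma~\ref{lem:block} for
this $k$, with boundary $F_\delta\cup F'_\delta$ and epimorphism $\eta_\delta$.
Let $R_\delta$ be a copy of $R$, and put
\[
 B^\vee=B\vee\bigvee_\delta R_\delta,\qquad
 X^\vee=X\vee\bigvee_\delta R_\delta .
\]
There is a map $f_\delta\colon F_\delta\to B\vee R_\delta$ which restricts to
the attaching map of $\delta$ on $\partial F_\delta$ and which induces, with a
suitable path between base points,
\[
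 a_i\mapsto u_i,\qquad b_i\mapsto v_i,\qquad p_j\mapsto z_j,\qquad
 q_j\mapsto1.
\]
Form $B'$ by attaching each $M_\delta$ to $B^\vee$ along $f_\delta$. In the
interior of $F'_\delta$ choose simple closed curves $c_1,d_1,\dots,c_k,d_k$
which are disjoint except that $c_i$ crosses $d_i$ once. Form $X'$ by attaching
a $2$-cell to $B'$ along each of these curves, for every $\delta$. Note that
the cells $\delta$ are not part of $X'$.

Extend $\rho$ trivially over $R_\delta$ and $M_\delta$. Extend $\sigma$ over
them by $\varepsilon$ and $\eta_\delta$, followed by $E\to J$. These
definitions agree on $\pi_1F_\delta$ by Lemma~\ref{lem:block}(1). Let $P'$ be
the normal closure in $\pi_1B'$ of the images of $P$ and of all
$\ker\eta_\delta$. Both $\rho$ and $\sigma$ are trivial on $P'$.

\begin{lemma}
\label{lem:step}
The pair $(X',B')$ is admissible. The inclusion $B\subset B'$ induces an
injection $\pi_1X\to\pi_1X'$, and the resulting map
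$H_2(\pi_1X;\C_\rho)\to H_2(\pi_1X';\C_\rho)$ is zero.
\end{lemma}

\begin{proof}
The normal subgroup $[P',P']$ contains the image of the perfect group $P$, and
hence the images of all $a_i$, $b_i$ and $q_j$. By Lemma~\ref{lem:block}(2) it
contains the image of $\ker\eta_\delta$. So $P'$ is perfect. Since
$\pi_1F'_\delta\leq\ker\eta_\delta$, condition (A2) holds.

In the rest of the proof homology has coefficients in $\C_\rho$, which is
constant on $M_\delta$ and $R_\delta$. In the Mayer--Vietoris sequence
\[
 H_2(B^\vee)\oplus\bigoplus H_2(M_\delta)\to H_2(B')\to
 \bigoplus H_1(F_\delta)\to H_1(B^\vee)\oplus\bigoplus H_1(M_\delta)
\]
the first term vanishes. An element in the kernel of the last map has trivial
image in $H_1(B^\vee,B)=\bigoplus H_1(R_\delta)$, so it does not involve any
$p_j$. It is then zero by Lemma~\ref{lem:block}(4). This proves (A3).

Choose a map from $F'_\delta$ onto a disc which is a homeomorphism on the
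boundary. Identifying the disc with $\delta$ extends $f_\delta$ to a map
$\bar f_\delta\colon\partial M_\delta\to X^\vee$. Let $X''$ be obtained by
attaching each $M_\delta$ to $X^\vee$ along $\bar f_\delta$. The union of
$F'_\delta$ with its $2k$ new $2$-cells is contractible, so the map to the disc
extends to a homotopy equivalence on this union. Gluing gives a homotopy
equivalence $X'\to X''$ which is the identity on $B$.

The composite of $\bar f_\delta$ with the retraction $X^\vee\to R_\delta$
induces $\psi$. So the kernel of $(\bar f_\delta)_*$ misses $\Phi_{M_\delta}$
by Lemma~\ref{lem:block}(3). We apply Lemma~\ref{lem:glue} to one $M_\delta$
after another, noting that the kernels do not change in the process. It shows
that $X''$ is aspherical and that $\pi_1X^\vee$ embeds in $\pi_1X''$. This
proves (A1) and the injectivity.

By (A3) for $B$, the group $H_2(X)=H_2(X^\vee)$ embeds in
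$H_2(X^\vee,B^\vee)$, which has the cells $\delta$ as a basis. The class
$(\bar f_\delta)_*[\partial M_\delta]$ maps to a non-zero multiple of $\delta$.
So these classes span $H_2(X)$, and each of them bounds in $X''$.
\end{proof}

Starting from Lemma~\ref{lem:seed}, put $(X_{n+1},B_{n+1})=(X_n',B_n')$ and
\[
 G_J=\bigcup_{n\geq0}\pi_1X_n .
\]
The group $G_J$ is countable, and it is torsion-free because each $X_n$ is a
finite aspherical complex. It comes with a homomorphism
$\rho\colon G_J\to\C^\times$ and an epimorphism $\sigma\colon G_J\to J$.

\section{The Geometric Dimension of the Whole Group}

\begin{lemma}
\label{lem:tower}
Let $L$ be a connected $2$-complex and let $\rho\colon\pi_1L\to\C^\times$ be a
homomorphism with $H_2(L;\C_\rho)=0$. Then $\rho$ is trivial on every finitely
generated subgroup $S\leq\pi_1L$ with finite abelianisation.
\end{lemma}

\begin{proof}
We may assume that $L$ is simplicial. The group $S$ is a quotient of a finitely
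presented group with finite abelianisation. So there are a finite connected
simplicial complex $Y$ with $H^1(Y;\Z)=0$ and a simplicial map $Y\to L$ taking
$\pi_1Y$ onto $S$.

Consider the factorisations $Y\to T\to L$ into simplicial maps such that
$Y\to T$ is surjective, $\dim T\leq2$ and $H_2(T;\C_\rho)=0$. The image of $Y$
in $L$ gives one, because the vanishing of $H_2$ passes to subcomplexes of a
$2$-complex. Choose one for which $T$ has as many vertices as possible.

Suppose that $T$ has a connected infinite cyclic cover $\widetilde T$. The
chain complex $C_*(\widetilde T;\C_\rho)$ consists of free
$\C[z^{\pm1}]$-modules and reduces to $C_*(T;\C_\rho)$ modulo $z-1$. A non-zero
$2$-cycle, divided by the highest possible power of $z-1$, would reduce to a
non-zero $2$-cycle of $T$. Hence $H_2(\widetilde T;\C_\rho)=0$. Since
$H^1(Y;\Z)=0$, the map $Y\to T$ lifts to $\widetilde T$, and its image $T'$
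gives another factorisation of the kind considered. By maximality the
surjection $T'\to T$ is bijective on vertices, so it is an isomorphism. Then
the cover has a section, which is impossible.

Thus $H^1(T;\Z)=0$ and $\chi(T)\geq1$. If $\rho$ were non-trivial on $S$, then
$H_0(T;\C_\rho)$ would vanish as well as $H_2(T;\C_\rho)$. This would give
$\chi(T)=-\dim H_1(T;\C_\rho)\leq0$.
\end{proof}

\begin{theorem}
\label{thm:lower}
The group $G_J$ satisfies $\gd G_J\geq3$.
\end{theorem}

\begin{proof}
Homology commutes with direct limits, so $H_2(G_J;\C_\rho)=0$ by
Lemma~\ref{lem:step}. The group $G_J$ contains the subgroup $S$ of
Lemma~\ref{lem:seed}. An aspherical $2$-complex with fundamental group $G_J$
would therefore contradict Lemma~\ref{lem:tower}.
\end{proof}

\begin{remark}
Each $M_\delta$ collapses from $F'_\delta$ onto a $2$-complex containing
$F_\delta$, so each $X_n$ is homotopy equivalent to a finite $2$-complex.
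Hence every finitely generated subgroup of $G_J$ has geometric dimension at
most $2$.
\end{remark}

\section{The Geometric Dimension of the Subgroups}

Let $I$ be a proper subgroup of $J$, of index $e\geq2$, and put
$H=\sigma^{-1}(I)\leq G_J$. We write $\widehat X_n$ and $\widehat B_n$ for the
connected $e$-fold covers determined by $H$.

We shall delete one lift of every $2$-cell of $X_n\setminus B_n$. Two
observations guide the choice. A connected $3$-manifold can be collapsed through
a single boundary disc. And the boundary of $F'_\delta$ is already killed by the
discs on the $c_i$ alone, or by those on the $d_i$ alone.

\begin{lemma}
\label{lem:collapse}
There are subcomplexes $Y_n\subset\widehat X_n$ containing $\widehat B_n$, and
complexes $Z_n$ containing both $\widehat X_n$ and $Y_{n+1}$, with the two
copies of $\widehat B_n$ identified, such that
\begin{enumerate}
\item $Z_n$ deformation retracts onto $Y_{n+1}$, and
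\item $Z_n$ deformation retracts onto a space obtained from $Y_n$ by attaching
cells of dimension at most $2$.
\end{enumerate}
\end{lemma}

\begin{proof}
The complex $Y_n$ will be obtained from $\widehat X_n$ by deleting the interior
of one of the $e$ lifts of each $2$-cell of $X_n\setminus B_n$. For $n=0$ the
choice is arbitrary. Suppose that $Y_n$ has been chosen. Let $\delta$ be a
$2$-cell of $X_n\setminus B_n$, with lifts $\delta_1,\dots,\delta_e$, numbered
so that $\delta_1$ is the deleted one.

Let $\widehat M_\delta$ be the induced $e$-fold cover of $M_\delta$. It is
connected, because $\sigma$ maps $\pi_1M_\delta$ onto $J$. Since $\sigma$ is
trivial on $\pi_1F'_\delta$, the boundary of $\widehat M_\delta$ consists of
the preimage $\widehat F$ of $F_\delta$ and $e$ disjoint copies
$F'_1,\dots,F'_e$ of $F'_\delta$. Number them so that $\partial F'_j$ is
attached along the boundary of $\delta_j$. To define $Y_{n+1}$, delete the
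lifted $2$-cells along the curves $c_i$ in $F'_1$ and those along the curves
$d_i$ in $F'_2$, for every $\delta$.

Let $U_j$ be a handlebody bounded by $F'_j$ together with a disc, which we
identify with $\delta_j$. Choose it so that its meridian discs are bounded by
the $d_i$ if $j=1$, and by the $c_i$ if $j\geq2$. Then
\[
 W_\delta=\widehat M_\delta\cup U_1\cup\dots\cup U_e
\]
is a compact connected $3$-manifold with boundary
$\widehat F\cup\delta_1\cup\dots\cup\delta_e$. Form $Z_n$ from $\widehat X_n$
in three steps. First attach the $1$-cells covering the $R_\delta$. Then attach
each $W_\delta$ along its boundary, using the lift of $f_\delta$ on
$\widehat F$. Finally attach $2$-cells along the curves $d_i$ in $F'_j$ for
$j\geq3$.

The complex $Z_n$ contains $\widehat B_{n+1}$. The $2$-cells of
$Y_{n+1}\setminus\widehat B_{n+1}$ are precisely the meridian discs of the
$U_j$ and the cells attached in the last step, so $Y_{n+1}\subset Z_n$. Cutting
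$U_j$ along its meridian discs leaves a ball with $\delta_j$ in its boundary.
Pushing $\delta_j$ across this ball retracts $U_j$ onto the union of $F'_j$ and
the meridian discs. This proves (1).

For (2), triangulate $W_\delta$ so that $\delta_1$ is a triangle. As $W_\delta$
is connected, we can collapse all its tetrahedra one after another, entering
through $\delta_1$ and following a spanning tree of the dual graph. What
remains is a $2$-complex which meets $\partial W_\delta$ in
$\widehat F\cup\delta_2\cup\dots\cup\delta_e$. This part of the boundary is
attached to $Y_n$ and the new $1$-cells. Nothing else is attached to the
interior of $\delta_1$, and we may take the curves used in the last step to lie
in the $1$-skeleton of $W_\delta$. So these collapses define the required
deformation retraction of $Z_n$.
\end{proof}

\begin{theorem}
\label{thm:upper}
If $I$ is a proper subgroup of $J$, then the subgroup $H=\sigma^{-1}(I)$ of
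$G_J$ satisfies $\gd H\leq2$.
\end{theorem}

\begin{proof}
The retractions $Z_n\to Y_{n+1}$ give a sequence of based maps
\[
 Y_0\subset\widehat X_0\to Y_1\subset\widehat X_1\to
 Y_2\subset\widehat X_2\to\cdots .
\]
The composite $\widehat X_n\to\widehat X_{n+1}$ extends the inclusion
$\widehat B_n\subset\widehat B_{n+1}$, and $\pi_1\widehat B_n$ maps onto
$\pi_1\widehat X_n$. So it induces the inclusion of $H\cap\pi_1X_n$ in
$H\cap\pi_1X_{n+1}$. Since every $\widehat X_n$ is aspherical, it follows that
\[
 \varinjlim\pi_1Y_n=H\qquad\text{and}\qquad
 \varinjlim\pi_iY_n=0\quad\text{for }i\geq2.
\]

We now replace the $Y_n$ by an increasing sequence of $2$-complexes $L_n$,
starting with $L_0=Y_0$. Suppose that a homotopy equivalence $Y_n\to L_n$ is
given. By Lemma~\ref{lem:collapse}(2) it extends to a homotopy equivalence
$Z_n\to L_{n+1}$, where $L_{n+1}$ is obtained from $L_n$ by attaching cells of
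dimension at most $2$. By Lemma~\ref{lem:collapse}(1) the restriction
$Y_{n+1}\to L_{n+1}$ is a homotopy equivalence. Under these equivalences the
map $Y_n\to Y_{n+1}$ corresponds, up to based homotopy, to the inclusion
$L_n\subset L_{n+1}$. Therefore $\bigcup_nL_n$ is an aspherical $2$-complex
with fundamental group $H$.
\end{proof}

\section{The Finitely Generated Case}
\label{sec:fg}

We use the following standard fact. If a group acts on a tree with free edge
stabilisers and with vertex stabilisers of geometric dimension at most $2$,
then it has geometric dimension at most $2$. Indeed, the corresponding graph of
aspherical spaces can be chosen to have a $2$-dimensional total space.

\begin{proof}[Proof of the Main Theorem]
Every subgroup $J\leq Q$ outside $\frakF$ is non-trivial, so $G_J$ is defined.
Let $\Gamma$ be the free product of all these groups $G_J$, a copy of $\Z^2$,
and a finitely generated free group mapping onto $Q$. The maps $G_J\to J$
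extend to an epimorphism $\sigma\colon\Gamma\to Q$ which is trivial on $\Z^2$.

We embed $\Gamma$ in a finitely generated group by the method of Higman,
Neumann and Neumann~\cite{HNN}. Let $g_0,g_1,\dots$ be the elements of
$\ker\sigma$, and put
\[
 G=\langle\Gamma,a,b,s\mid
 s(a^{-i}ba^i)s^{-1}=g_i\,b^{-i}ab^i\text{ for }i\geq0\rangle.
\]
Projecting to the free group on $a$ and $b$ shows that each of the two
sequences $a^{-i}ba^i$ and $g_ib^{-i}ab^i$ is a basis of a free subgroup. So
$G$ is an HNN extension of $\Gamma*\langle a\rangle*\langle b\rangle$ over a
free group, and it is torsion-free. It is generated by $a$, $b$, $s$ and a
transversal of $\ker\sigma$ in $\Gamma$. Extend $\sigma$ to $G$ by sending $a$,
$b$ and $s$ to $1$.

Let $I\in\frakF$. The group $\sigma^{-1}(I)$ meets a conjugate of $G_J$ in a
group isomorphic to the preimage in $G_J$ of $J\cap qIq^{-1}$, for some
$q\in Q$. The subgroup $J\cap qIq^{-1}$ belongs to $\frakF$, so it is a proper
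subgroup of $J$, and Theorem~\ref{thm:upper} applies. Using the fact above,
first for the free product and then for the HNN extension, we get
$\gd\sigma^{-1}(I)\leq2$. Since $\sigma^{-1}(I)$ contains $\Z^2$, its geometric
and cohomological dimensions both equal $2$.

In particular $\cd\ker\sigma=2$. Serre's theorem gives $\cd G=2$, and the
Eilenberg--Ganea theorem gives $\gd G\leq3$. If $J\notin\frakF$, then
$\sigma^{-1}(J)$ contains $G_J$, and so $\gd\sigma^{-1}(J)=3$ by
Theorem~\ref{thm:lower}.
\end{proof}

\end{document}
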